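# Asymptotic stability of solitary waves of the Vlasov–Poisson system for ions on the line

Claude

*Autonomous unpublished manuscript*

**Abstract.** We use virial inequalities and Kato smoothing to study small ion-acoustic solitary waves of the Vlasov–Poisson system with Boltzmann electrons. For the relativistic velocity $p/\sqrt{1+p^2}$ we prove orbital and asymptotic stability under perturbations of small relative energy, with no a priori assumption on the solution. For classical ions we prove the same under one assumption: the ion velocities stay below a fixed value smaller than the speed of the wave.

## 1. Introduction

We study the Vlasov–Poisson system for ions,

$$
\partial_tf+v(p)\,\partial_xf-\partial_x\phi\,\partial_pf=0,\qquad -\partial_x^2\phi+e^{\phi}=\int_{\mathbb R}f\,dp,\qquad v(p)=\frac{p}{\sqrt{1+\gamma p^2}}. \tag{1.1}
$$

Here $f(t,x,p)\ge0$ is the density of ions with position $x\in\mathbb R$ and momentum $p\in\mathbb R$, $\phi$ is the electrostatic potential and $e^\phi$ is the electron density. The value $\gamma=0$ gives the classical model, and $\gamma=1$ is the usual normalization of relativistic Vlasov–Poisson systems [7]. The kinetic energy is $K(p)=\int_0^pv$.

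Traveling waves of Vlasov–Poisson systems go back to Bernstein, Greene and Kruskal [4]; see Suzuki, Takayama and Zhang [20] for a recent existence theory. Many periodic waves are unstable [9, 14]. Spectral and linear stability results for periodic waves are due to Guo and Lin [8] and Weder [22]. Nonlinear damping is known near homogeneous equilibria [17], and exponential weights give the nonlinear stability of supersonic boundary layers [21]. Han-Kwan [10] derived the KdV equation from the classical ion model on finite time scales. For the solitary waves of (1.1) we know of no earlier stability theorem, linear or nonlinear.

The closest work concerns the fluid counterpart of (1.1), the isothermal Euler–Poisson system. Bae and Kwon [3] proved the linear stability of its small solitary waves. Bae, Cuccagna and Maeda [1] showed that a solution converges locally to a solitary wave if it is assumed to stay $H^1$-close to one for all times. They close a virial inequality for the energy density by a Kato smoothing estimate [13] for the potential; see also [2, 5].

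We carry this idea to the kinetic equation, where there are three difficulties. In the frame of the wave, the distribution is not a monotone function of the particle energy, so the energy–Casimir method [11] does not give orbital stability. Derivatives of $f$ grow under free transport, so they should not enter the estimates. Finally, the linearized problem is not a finite system of ODEs, so the Jost functions of [1] are not available.

### 1.1. Main results

The background state $\mu$ satisfies the following hypotheses.

**(H1)** $\mu=F\circ K$ and $\int\mu\,dp=1$. Here $F\in C^2([0,\infty))$ and, for some $b>0$ and $E_b=K(b)$, we have $F'<0$ on $[0,E_b)$ and $F=0$ on $[E_b,\infty)$.

**(H2)** We have $3\gamma\int p^2\mu\,dp<2$, and the decreasing function

$$
\sigma(c)=-\int\frac{\mu'(p)}{c-v(p)}\,dp=\int\frac{\mu(p)v'(p)}{(c-v(p))^2}\,dp
$$

equals $1$ at some $c_s>v(b)$. We call $c_s$ the sound speed.

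For $\gamma=0$, (H2) holds whenever $b\le1$. For $\gamma\ge1$, the sound speed always exists and satisfies $c_s>\sup v$. Both facts are checked in Appendix A.

For $c$ slightly larger than $c_s$ there is a solitary wave $(f_c,\phi_c)(x-ct)$ with $\phi_c>0$; see Lemma 3.1. If $v(p)<c$, let $W_c(x,p)\le p$ be the solution of

$$
K(W_c)-cW_c=K(p)-cp+\phi_c(x). \tag{1.2}
$$

This is the momentum that the ion at $(x,p)$ has far from the wave. Then $f_c=\mu(W_c)$ where $v(p)<c$, and $f_c=0$ elsewhere.

We measure perturbations by a relative energy. Extend $F$ to a $C^2$ function on $\mathbb R$ which is affine near $-\infty$ and has $F'<0$ on $(-\infty,E_b)$. With $F^{-1}:[0,\infty)\to(-\infty,E_b]$, set

$$
H(f,E)=\int_{F(E)}^f\big(E-F^{-1}(z)\big)\,dz\ \ge 0 .
$$

Given speeds $c_s\le v_*<c_0$, fix a smooth $\chi:\mathbb R\to[0,1]$ equal to $1$ on $(-\infty,v_*]$ and to $0$ on $[(v_*+c_0)/2,\infty)$. For $c$ near $c_0$ define

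$$
q_c=\chi(v(p))\,(p-W_c),\qquad E_c=K(p-q_c),\qquad \mathcal H_c(f)=\iint H(f,E_c)\,dp\,dx .
$$

If $\gamma\ge1$, then simply $E_c=K(W_c)$. By Lemma 3.2,

$$
\|f-f_c\|_{L^2}^2\lesssim\mathcal H_c(f)\lesssim\|f-f_c\|_{L^2}^2+\|(1+K)(f-f_c)\|_{L^1}.
$$

We call $f_0\ge0$ *admissible* if it is $C^1$ with bounded gradient, vanishes for large $|p|$, and $(1+x^2)(f_0-\mu)$ is bounded. Such data generate global solutions (Appendix B). None of the constants below depends on the bounds in this definition.

**Theorem 1.1.** *Let $\gamma\ge1$ and assume (H1), (H2). There is $\bar c>c_s$ with the following property. For any $c_s<c_*<c_0<\bar c$ there are $\delta_0,C>0$ such that, if $f_0$ is admissible and $\delta^2:=\mathcal H_{c_0}(f_0)\le\delta_0^2$, then there are $c,X\in C^1([0,\infty))$ with*

$$
\mathcal H_{c(t)}\big(f(t,\cdot+X(t),\cdot)\big)\le C\delta^2,\qquad |c(t)-c_0|\le C\delta\qquad\text{for all }t\ge0 .
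$$

*Moreover, $c(t)$ and $\dot X(t)$ have a common limit $c_+$ as $t\to+\infty$, and*

$$
\|f(t)-f_{c_+}(\cdot-X(t),\cdot)\|_{L^2(\{x>c_*t\}\times\mathbb R)}+\|\phi(t)-\phi_{c_+}(\cdot-X(t))\|_{H^1(x>c_*t)}\longrightarrow0 . \tag{1.3}
$$

This is a case of the next theorem, which includes classical ions. It says that the wave can be destabilized only by fast ions passing near it.

**Theorem 1.2.** *Let $\gamma\ge0$ and assume (H1), (H2). There is $\bar c>c_s$ such that for any $c_s\le v_*<c_*<c_0<\bar c$ there are $\alpha,\delta_0,C>0$ for which the following holds. Let $f_0$ be admissible with $\delta^2:=\mathcal H_{c_0}(f_0)\le\delta_0^2$. Then there are $T_*\in(0,\infty]$ and $c,X\in C^1([0,T_*))$, with $c(0)=c_0$ and $X(0)=0$, such that the quantities*

$$
h=H\big(f(t,x+X(t),p),E_{c(t)}(x,p)\big),\qquad \mathcal F(T)=\int_0^T\!\!\iint_{v(p)>v_*}e^{-2\alpha|x|}\,v\,h\,dp\,dx\,dt
$$

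*have these properties.*

*(a) If $T_*<\infty$, then $\mathcal F(T_*)=\delta_0^2$. For every $T<T_*$,*

$$
\iint h(T)+\int_0^T\!\!\iint e^{-2\alpha|x|}h\le C\big(\delta^2+\mathcal F(T)\big),\qquad \int_0^T|\dot c|\,dt\le C\big(\delta+\mathcal F(T)\big). \tag{1.4}
$$

*(b) Suppose that $f(t,x,p)=0$ whenever $v(p)>v_*$ and $t\ge0$. Then $\mathcal F=0$ and $T_*=\infty$, the functions $c$ and $\dot X$ have a common limit $c_+$, and (1.3) holds.*

**Remark 1.3.** For $\gamma=0$ the conclusion for infinite time is conditional. We do not prove that the radiation behind the wave never accelerates an ion beyond $v_*$. Remark 4.5 excludes this for times of order $1/\delta$. For $\gamma\ge1$ the wave is faster than the limiting speed of the ions, which is possible because the field in (1.1) is instantaneous. In plasma units, $\gamma\ge1$ means that the electron temperature is at least the ion rest energy.

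The proof has the two steps of [1]. The first is a virial inequality in the tradition of Martel and Merle [15]. We apply it to $H(f,E_c)$, where $E_c$ is constant along the orbits of the slow ions in the wave. As a result, every localized error term coming from these ions contains the perturbation of the potential or a modulation parameter. The sign of the flux follows from Young's inequality for $H$ and from $\sigma(c)<1$.

The second step bounds the potential by Kato smoothing. As in [1], we cut off the perturbation and control the commutator by a stronger virial weight ahead of the wave. Our smoothing estimate uses the exponential weights of Pego and Weinstein [19] and is causal, so it also yields orbital stability. Deducing stability from weighted linear decay when the energy–momentum functional is indefinite goes back to Friesecke and Pego [6] and Mizumachi [16]. The spectral problem is reduced to that of KdV, as in [3, 18]; here the reduction is a compactness argument. The modulation parameters are defined by an ODE, like the shifts of Kang and Vasseur [12].

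## 2. Notation

1. We write $\dot u=\partial_tu$ and $u'=\partial_xu$. On $F$, $\mu$, $v$ and $\sigma$ a prime denotes the derivative in their own variable.

2. We set $\varepsilon(c)=\sqrt{1-\sigma(c)}$ and $\sigma_1=-\sigma'(c_s)>0$. Once $c_0$ is fixed,
$$
\alpha=\varepsilon(c_0)/20,\qquad \zeta=e^{-10\alpha|x|},\qquad \tau=e^{-18\alpha|x|},\qquad \|\psi\|_{\widetilde\Sigma}=\|\zeta\psi\|_{L^2}+\|\zeta\psi'\|_{L^2}.
$$

3. The spaces $L^2_\alpha$ and $H^k_\alpha$ have norms $\|u\|_\alpha=\|e^{\alpha x}u\|_{L^2}$ and $\|e^{\alpha x}u\|_{H^k}$. On $L^2_\alpha$, the operator $\partial_x$ has the bounded inverse $\partial_x^{-1}=-\int_x^\infty$.

4. $G=(1-\partial_x^2)^{-1}$ is convolution with $\frac12e^{-|x|}$, so $|(Gu)'|\le G|u|$. We denote by $\widetilde G$ convolution with $\frac12e^{-(1-4\alpha)|x|}$.

5. We fix $r>0$ with $v(b+5r)<c_s$.

6. For $R\ge1$ we set
$$
\omega_R=e^{2\alpha R}\operatorname{sech}\big(2\alpha(x-R)\big)+e^{4\alpha R}\operatorname{sech}\big(4\alpha(x-R)\big),\qquad \Psi_R=1+\int_{-\infty}^x\omega_R .
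$$
Then $|\omega_R'|\le4\alpha\omega_R$ and $\omega_R''\le16\alpha^2\omega_R$. Since $e^{-|z|}\le\operatorname{sech}z\le2e^{-|z|}$,
$$
e^{-2\alpha|x|}\le\omega_R\le C_Re^{-2\alpha|x|},\qquad \Psi_R+\omega_R\le(5+2/\alpha)\,e^{4\alpha|x|}, \tag{2.1}
$$
$$
e^{2\alpha x}\le2\omega_R\ \text{ on }(-\infty,R+1],\qquad e^{2\alpha x}\le2e^{-2\alpha R}\omega_R\ \text{ on }[R,R+1]. \tag{2.2}
$$

7. We first choose $\bar c$ close to $c_s$ and fix the speeds. Then we choose $R$ large, $\delta_1$ small and $\delta_0$ small, in this order. Implicit constants may depend on $F$, $\gamma$, $\chi$ and the speeds. They do not depend on $R$, $\delta_1$, the time interval or the solution. Constants $C_R$ may also depend on $R$.

## 3. Solitary waves, linearization and modulation

### 3.1. Solitary waves

For $|w|\le b$, $c$ near $c_s$ and $\phi$ small, let $\mathsf P(\phi,c,w)$ be the solution near $w$ of $K(\mathsf P)-c\mathsf P+\phi=K(w)-cw$. It is smooth, and $\partial_\phi\mathsf P=(c-v(\mathsf P))^{-1}$. The density of $f_c$ is

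$$
\rho_c=N(\phi_c,c),\qquad N(\phi,c)=-\int\mu'(w)\,\mathsf P(\phi,c,w)\,dw .
$$

So we obtain a solitary wave from any small positive homoclinic solution of

$$
\phi_c''=e^{\phi_c}-N(\phi_c,c). \tag{3.1}
$$

We write

$$
P(x,w)=\mathsf P(\phi_c(x),c,w),\qquad s=c-v(P),\qquad \mathcal A=-\partial_x^2+e^{\phi_c}-\partial_\phi N(\phi_c,c).
$$

Then $P'=\phi_c'/s$, $\ \partial_\phi N(\phi_c,c)=-\int\mu's^{-1}dw$ and $\mathcal A\phi_c'=0$. The next lemma is proved in Appendix A.

**Lemma 3.1.** *There are $\nu>0$ and $\bar c>c_s$ such that for $c\in(c_s,\bar c)$ and $\varepsilon=\varepsilon(c)$, equation (3.1) has an even positive solution $\phi_c=\nu^{-1}\varepsilon^2Q_\varepsilon(\varepsilon x)$. The function $Q_\varepsilon(y)$ is smooth in $(y,\varepsilon^2)$ up to $\varepsilon=0$, where it equals $Q=\frac32\operatorname{sech}^2(y/2)$. It is $O(e^{-19|y|/20})$, as is each of its derivatives, uniformly in $\varepsilon$. Furthermore,*

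$$
e^{\phi_c}-\partial_\phi N(\phi_c,c)=\varepsilon^2\big(1-2Q(\varepsilon x)+O(\varepsilon^2)\big),\qquad d_c:=-\iint\mu'(w)(P-w)\,\partial_cP\,dw\,dx>0 . \tag{3.2}
$$

By (1.2) we have $0\le p-W_c\le\phi_c/(c-v(p))$ and

$$
\big(c-v(W_c)\big)\,\big(\partial_x,\partial_p,\partial_c\big)W_c=\big(-\phi_c',\ c-v(p),\ p-W_c-\partial_c\phi_c\big).
$$

We take $\bar c$ so close to $c_s$ that $p-W_c\le r$ for $p\le b+5r$. Since $W_c$ increases with $p$, it follows that $f_c$ is supported in $|p|\le b+r$, that $|p-q_c|\ge b+r$ for $|p|\ge b+2r$, and that $f_c=F(E_c)$ everywhere. For $c$ near $c_0$, uniformly in $p$,

$$
\phi_c+|\nabla_{x,c}\phi_c|+|q_c|+|\nabla_{x,p,c}\,q_c|\lesssim\tau . \tag{3.3}
$$

### 3.2. Relative energy

Given $f\ge0$, we set

$$
g=f-f_c,\qquad h=H(f,E_c),\qquad \mathfrak h=\int h\,dp,\qquad \mathfrak m=\int(1+|v|)|g|\,dp .
$$

**Lemma 3.2.** *The function $H$ is $C^1$ on $[0,\infty)\times\mathbb R$, and $\partial_EH=f-F(E)$. For $|y|\le1$,*

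$$
y\,(f-F(E))\le H(f,E)+\Big(\tfrac12|F'(E)|y^2+C|y|^3\Big)1_{E\le E_b+1}. \tag{3.4}
$$

*Moreover,*

$$
g^2+(1+K)f\,1_{|p|\ge b+2r}\lesssim h\lesssim g^2+(1+K)|g|,\qquad \mathfrak m\lesssim\sqrt{\mathfrak h}+\mathfrak h . \tag{3.5}
$$

*Proof.* The formula for $\partial_EH$ holds because $F'(E)\big(E-F^{-1}(F(E))\big)=0$ for all $E$. Hence, for every real $y$,

$$
0\le H(f,E-y)=H(f,E)-y(f-F(E))+\int_0^y\big(F(E-z)-F(E)\big)dz .
$$

Taylor's formula gives (3.4). Bounding the last integral by $\|F'\|_\infty y^2/2$ and optimizing in $y$ gives $h\gtrsim g^2$.

If $E\ge E_b$, then $H\ge(E-E_b)f$. For $|p|\ge b+2r$ we have $E_c-E_b\gtrsim1+K(p)$, since $|p-q_c|\ge b+r$ and $q_c$ is bounded. This completes the lower bound for $h$. The upper bound follows from $|F^{-1}(z)|\lesssim1+z$. The bound for $\mathfrak m$ follows from Cauchy–Schwarz on $|p|\le b+2r$ and from $|v|\lesssim1+K$. ∎

### 3.3. Linearized system

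Let $\mathcal T_c=(v-c)\partial_x-\phi_c'\partial_p$, so that $\mathcal T_cW_c=0$. With two modulation parameters $a(t)$ and $\beta(t)$, the linearized Vlasov equation is

$$
(\partial_t+\mathcal T_c)g=\Gamma_c(\psi,a,\beta):=\psi'\partial_pf_c+a\,\partial_xf_c-\beta\,\partial_cf_c . \tag{3.6}
$$

On the support of $f_c$ we use the coordinates $(x,w)$, where $p=P(x,w)$. In them $\mathcal T_c=-s\partial_x$, and

$$
\partial_pf_c=\frac{\mu'(w)\,s}{c-v(w)},\qquad \partial_pf_c\,dp=\mu'(w)\,dw,\qquad (\partial_xf_c,\partial_cf_c)=-(P',\partial_cP)\,\partial_pf_c .
$$

Therefore $g=-\ell\,\partial_pf_c$ solves (3.6) if $\ell(t,x,w)$ solves

$$
\dot\ell-(s\ell)'+\psi'=aP'-\beta\,\partial_cP . \tag{3.7}
$$

For such $g$, the integrals $\int g\,dp$ and $\iint q_cg\,dp\,dx$ are respectively

$$
n[\ell]=-\int\mu'\ell\,dw,\qquad \Pi[\ell]=-\iint\mu'(P-w)\,\ell\,dw\,dx .
$$

In particular $d_c=\iint q_c\,\partial_cf_c$.

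### 3.4. Modulation

Let $f$ be a solution with admissible data. We write

$$
f(t,x+X,p)=f_c+g,\qquad \phi(t,x+X)=\phi_c+\psi,\qquad n=\int g\,dp,\qquad J=\int vg\,dp,
$$

where $(c,X)$ is the solution of

$$
a:=\dot X-c=-\int\psi\,\phi_{c_0}'\,dx,\qquad \dot c=\iint q_c\,g\,dp\,dx,\qquad (c,X)(0)=(c_0,0). \tag{3.8}
$$

The right-hand sides are $C^1$ in $(t,c,X)$, so this ODE has a unique maximal solution with $c$ near $c_0$. From now on $f$ and $\phi$ denote the translated functions. With $D=\partial_t-\dot X\partial_x$, system (1.1) becomes

$$
(D+v\partial_x-\phi'\partial_p)g=\Gamma_c(\psi,a,\dot c),\qquad -\psi''+e^{\phi_c}(e^\psi-1)=n . \tag{3.9}
$$

The relative energy density is

$$
\mathfrak e=\mathfrak h+\tfrac12\psi'^2+e^{\phi_c}U(\psi),\qquad U(\psi)=\psi e^\psi-e^\psi+1\ge0 .
$$

Finally, we set

$$
\mathcal H(t)=\int\mathfrak h\,dx,\qquad \mathcal N_0^2=\int e^{-2\alpha|x|}\mathfrak h\,dx,\qquad \mathcal N_R^2=\int\omega_R\,\mathfrak h\,dx .
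$$

By (2.1), $\mathcal N_0\le\mathcal N_R$.

## 4. Main estimates

Theorem 1.2 rests on the following a priori bound.

**Proposition 4.1.** *There are $\delta_1,C>0$ such that (1.4) holds whenever $(c,X)$ is defined on $I=[0,T]$ and*

$$
\mathcal H(t)^{1/2}+|c(t)-c_0|\le\delta_1\qquad\text{for }t\in I. \tag{4.1}
$$

It follows from three lemmas, proved in Sections 6, 7 and 9. In all three we assume (4.1) with $\delta_1$ small.

**Lemma 4.2.** *We have $\|\dot c\|_{L^1(I)}\lesssim\delta+\|\mathcal N_0\|_{L^2(I)}^2$.*

**Lemma 4.3 (Virial inequality).** *Let $c_1>v_*$, $\kappa>0$ and $0<m\le4\alpha$ satisfy $\sigma(c_1)\le1-m^2$. Let $\Psi\ge0$ be smooth and bounded, and let $\omega=\Psi'>0$ satisfy $|\omega'|\le m\omega$ and $\omega''\le m^2\omega$. Let $y\in C^1(I)$ satisfy $\dot y\ge c_1+\kappa$. Evaluate $\Psi$ and $\omega$ at $x+X(t)-y(t)$, and assume that then $\Psi+\omega\le Me^{4\alpha|x|}$. We have*

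$$
\begin{aligned}
\frac d{dt}\int\Psi\mathfrak e+\frac\kappa2\int\omega\mathfrak h\le{}&CM\big(\|\psi\|_{\widetilde\Sigma}+|\dot c|+\delta_1\mathcal N_0\big)\mathcal N_0\\
&+C\iint_{v>v_*}\big(\omega+Me^{-14\alpha|x|}\big)vh .
\end{aligned} \tag{4.2}
$$

*The constant $C$ and the smallness of $\delta_1$ depend on $c_1$ and $\kappa$, but not on $\Psi$, $y$ or $M$.*

**Lemma 4.4 (Smoothing inequality).** *We have*

$$
\|\psi\|_{L^2(I,\widetilde\Sigma)}+\|\dot c\|_{L^2(I)}\lesssim e^{\alpha R}\delta+\big(e^{-\alpha R}+\delta_1\big)\|\mathcal N_R\|_{L^2(I)} .
$$

We also use the following consequences of Lemma 5.1:

$$
\int\mathfrak e\,dx\lesssim\mathcal H,\qquad \|\psi\|_{\widetilde\Sigma}+|a|+|\dot c|\lesssim\mathcal N_0\le\mathcal H^{1/2}. \tag{4.3}
$$

*Proof of Proposition 4.1 assuming Lemmas 4.2–4.4.* Since $\sigma(c_0)=1-400\alpha^2$, there is $c_1\in(v_*,c_0)$ with $\sigma(c_1)\le1-16\alpha^2$. Apply Lemma 4.3 with $m=4\alpha$, $\kappa=(c_0-c_1)/2$, $\Psi=\Psi_R$ and $y=X$. By (2.1), $M$ does not depend on $R$. Integrating (4.2) and using Lemma 4.4, we find

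$$
\begin{aligned}
\mathcal H(T)+\frac\kappa2\|\mathcal N_R\|_{L^2(I)}^2\le{}&C_R\big(\delta^2+\mathcal F(T)\big)+C_R\,\delta\,\|\mathcal N_R\|_{L^2(I)}\\
&+C\big(e^{-\alpha R}+\delta_1\big)\|\mathcal N_R\|_{L^2(I)}^2 .
\end{aligned}
$$

Fix $R$ large and $\delta_1$ small, so that the last coefficient is at most $\kappa/4$. This gives the first estimate in (1.4). The second follows from Lemma 4.2. ∎

*Proof of Theorem 1.2.* Let $T_*$ be the supremum of the times $T$ such that $(c,X)$ is defined on $[0,T]$, (4.1) holds and $\mathcal F(T)<\delta_0^2$. For $\delta_0$ small we have $T_*>0$, and Proposition 4.1 bounds the left side of (4.1) by $\delta_1/2$ on $[0,T_*)$. If $T_*<\infty$, then (4.3) shows that the solution of (3.8) continues beyond $T_*$, and (4.1) persists by continuity. So $\mathcal F(T_*)=\delta_0^2$. This proves (a).

In case (b) we have $\mathcal F=0$. Hence $T_*=\infty$, $\mathcal N_0\in L^2(0,\infty)$, and $c(t)$ has a limit $c_+$. Choose $v_*<c_1<c_2<c_*$ and $m\in(0,4\alpha]$ with $\sigma(c_1)\le1-m^2$. Apply Lemma 4.3 with

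$$
\Psi(x)=\int_{-\infty}^x\operatorname{sech}(mz)\,dz,\qquad y=y_0+c_2t .
$$

By (4.3), for $t\ge t_1$ and uniformly in $y_0$,

$$
\int\Psi(x+X(t)-y(t))\,\mathfrak e(t)\,dx\le\int\Psi(x+X(t_1)-y(t_1))\,\mathfrak e(t_1)\,dx+C\int_{t_1}^\infty\mathcal N_0^2\,dt .
$$

The right side is as small as we wish if we take first $t_1$ and then $y_0$ large. For large $t$ we have $y(t)<c_*t$. Therefore

$$
\int_{x+X(t)>c_*t}\mathfrak e(t)\,dx\longrightarrow0 .
$$

Together with (3.5) and $c(t)\to c_+$, this proves (1.3). Since $X(t)-c_*t\to+\infty$, we also get $a(t)\to0$. ∎

*Proof of Theorem 1.1.* Apply Theorem 1.2 with $v_*=c_s$. Since $c_s>\sup v$, the set $\{v(p)>v_*\}$ is empty. ∎

**Remark 4.5.** Suppose $f_0=0$ for $p>b+2r$. As long as the support of $f$ lies in $p\le b+5r$, we have $\mathcal F=0$. Along characteristics we then have

$$
\Big|\frac d{dt}W_c\Big|\lesssim|a|+|\dot c|+\|\psi'\|_\infty\lesssim\delta,
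$$

by (1.4) and Lemma 5.1. To reach $p=b+5r$, an ion must increase $W_c$ by at least $2r$. So for every $\gamma\geq 0$, (1.4) holds with $\mathcal F=0$ up to a time $T\gtrsim1/\delta$.

## 5. Estimates on the potential

Integrating (3.9) in $p$ gives

$$
Dn+J'=\mathcal R_0:=a\rho_c'-\dot c\,\partial_c\rho_c,\qquad |\mathcal R_0|\lesssim\tau(|a|+|\dot c|). \tag{5.1}
$$

Applying $D$ to the Poisson equation in (3.9) then gives

$$
(1-\partial_x^2)D\psi=-J'+\mathcal R_1,\qquad \mathcal R_1=\mathcal R_0-(e^\phi-1)D\psi-e^{\phi_c}(e^\psi-1)D\phi_c . \tag{5.2}
$$

**Lemma 5.1.** *Assume (4.1). For every bounded weight $\omega>0$ with $|\omega'|\le4\alpha\omega$, with constants independent of $\omega$,*

$$
\int\omega(\psi^2+\psi'^2)\lesssim\int\omega\mathfrak h . \tag{5.3}
$$

*Moreover,*

$$
|a|+|\dot c|+\|e^{-\alpha|x|}D\psi\|_{L^2}\lesssim\mathcal N_0,\qquad \|\psi\|_{W^{1,\infty}}+\|D\psi\|_{L^\infty}\lesssim\mathcal H^{1/2}. \tag{5.4}
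$$

*Proof.* By (3.5), $\|n\|_{H^{-1}}\lesssim\delta_1$. The contraction principle gives a solution of the Poisson equation in (3.9) of size $O(\delta_1)$ in $H^1$. By uniqueness (Appendix B), this solution is $\psi$. So for $\bar c-c_s$ and $\delta_1$ small, $|e^\phi-1|\le\frac14$, and $\psi=G(n-V_1\psi)$ with $|V_1|\le\frac14$. Thus

$$
\max(|\psi|,|\psi'|)\le G\mathfrak m+\tfrac14G|\psi| .
$$

By (3.5), Jensen's inequality and $G\mathfrak h\le\mathcal H\le1$, we have $(G\mathfrak m)^2\lesssim G\mathfrak h$ pointwise. Since $\omega(x)\le e^{4\alpha|x-z|}\omega(z)$, the operator $G$ has norm at most $2$ on $L^1(\omega)$, $L^2(\omega)$ and $L^\infty$. This gives (5.3) and the bound for $\|\psi\|_{W^{1,\infty}}$.

The bounds for $a$ and $\dot c$ follow from (3.8), (3.3) and (3.5). In particular $|D\phi_c|\lesssim\tau$, and (5.2) yields

$$
|D\psi|\le G\mathfrak m+\tfrac14G|D\psi|+CG\big(\tau(|a|+|\dot c|+|\psi|)\big).
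$$

We know that $D\psi\in H^1$ (Appendix B), so the same absorption proves the bounds for $D\psi$. ∎

## 6. Proof of Lemma 4.2

By (3.8), $\dot c=\iint q_cg$. Differentiating this with (3.9) and integrating by parts,

$$
\ddot c=\iint g\,\mathcal T_cq_c+\iint q_c\,\Gamma_c(\psi,a,\dot c)+\iint g\,\big(\dot c\,\partial_c-a\,\partial_x-\psi'\partial_p\big)q_c .
$$

The last integral is $O(\mathcal N_0^2)$ by (3.3), (3.5) and Lemma 5.1.

For $v\le v_*$ we have $\mathcal T_cq_c=-\phi_c'$. For $v>v_*$ we have $|\mathcal T_cq_c+\phi_c'|\lesssim v\tau$ and $v|g|\lesssim h$. So the first integral equals $-\int\phi_c'n+O(\mathcal N_0^2)$.

We have $\iint q_c\partial_xf_c=0$ by parity, and $\int q_c\partial_pf_c\,dp=\int(P-w)\mu'dw=1-\rho_c$. So the second integral equals $\int\psi\rho_c'-d_c\dot c$.

Finally, $\rho_c'=-\phi_c'''+e^{\phi_c}\phi_c'$, and the Poisson equation gives

$$
\int\psi\rho_c'-\int\phi_c'n=-\int\phi_c'e^{\phi_c}(e^\psi-1-\psi)=O(\mathcal N_0^2).
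$$

Hence $\ddot c=-d_c\dot c+O(\mathcal N_0^2)$. Here $d_c\ge d_{c_0}/2>0$, and $|\dot c(0)|\lesssim\delta$ by (5.4). Duhamel's formula proves the lemma. ∎

## 7. The virial inequality: proof of Lemma 4.3

**The local energy identity.** The operator $D+v\partial_x-\phi'\partial_p$ annihilates $f$. By Lemma 3.2,

$$
(D+v\partial_x-\phi'\partial_p)h=g\,\big(\mathcal T_c+\dot c\,\partial_c-a\,\partial_x-\psi'\partial_p\big)E_c .
$$

We have $\mathcal T_cE_c=0$ for $v\le v_*$. By (3.3), each of $\mathcal T_cE_c$, $\partial_cE_c$, $\partial_xE_c$ and $\partial_pE_c-v$ is $O((1+|v|)\tau)$. Therefore

$$
D\mathfrak h+\Big(\int vh\,dp\Big)'=-\psi'J+\mathcal R_2,\qquad |\mathcal R_2|\lesssim\tau\big(|a|+|\dot c|+|\psi'|\big)\mathfrak m+\tau\int_{v>v_*}vh\,dp . \tag{7.1}
$$

The Poisson equation and $dU/d\psi=\psi e^\psi$ give

$$
D\big(\tfrac12\psi'^2+e^{\phi_c}U\big)=(\psi D\psi')'+\psi Dn+e^{\phi_c}\big(U-\psi(e^\psi-1)\big)D\phi_c . \tag{7.2}
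$$

By (5.2), $D\psi'=J-GJ+(G\mathcal R_1)'$. Adding (7.1) and (7.2) and using (5.1), we get

$$
D\mathfrak e+\Big(\int vh\,dp+\psi\,GJ-\psi\,(G\mathcal R_1)'\Big)'=\mathcal R_3,\qquad \mathcal R_3=\mathcal R_2+\psi\mathcal R_0+O(\tau\psi^2).
$$

Set $\theta=\omega^{-1}G(\omega\psi)$, so that $|\theta|\le\widetilde G|\psi|\lesssim\delta_1$. Multiplying by $\Psi$ and integrating,

$$
\frac d{dt}\int\Psi\mathfrak e=-\int\omega\Big(\dot y\,\mathfrak e-\int vh\,dp-\theta J\Big)-\int\omega\psi\,(G\mathcal R_1)'+\int\Psi\mathcal R_3 . \tag{7.3}
$$

**The flux.** On $\{v\le v_*\}$ the function $v/(c_1-v)$ is bounded. We apply (3.4) there with $E=E_c$ and with $\theta v/(c_1-v)$ in place of $y$. We then multiply by $c_1-v$ and integrate in $p$. On bounded sets of $p$ we have $|F'(E_c)-F'(K)|\lesssim\tau$. Also

$$
\int\frac{|F'(K)|v^2}{c_1-v}\,dp=-\int\frac{\mu'v}{c_1-v}\,dp=c_1\sigma(c_1).
$$

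It follows that

$$
\int_{v\le v_*}\big((c_1-v)h-\theta vg\big)dp\ge-\tfrac12c_1\sigma(c_1)\theta^2-C(\tau+\delta_1)\theta^2 .
$$

On $\{v>v_*\}$ the same integrand is at least $-Cvh$, by (3.5).

The inequality $\omega''\le m^2\omega$ implies $(1-m^2)G\omega\le\omega$. By Cauchy–Schwarz, $(G(\omega\psi))^2\le G\omega\cdot G(\omega\psi^2)$. Hence

$$
\sigma(c_1)\int\omega\theta^2\le\frac{\sigma(c_1)}{1-m^2}\int\omega\psi^2\le\int\omega\psi^2 .
$$

Moreover $\dot y\,\mathfrak e\ge(c_1+\kappa)\mathfrak h+\frac12c_1\psi^2-C\delta_1\psi^2$, because $\phi_c>0$. Combining these bounds with (5.3), we obtain

$$
\int\omega\Big(\dot y\,\mathfrak e-\int vh\,dp-\theta J\Big)\ge(\kappa-C\delta_1)\int\omega\mathfrak h-C\int\omega\tau\theta^2-C\iint_{v>v_*}\omega vh . \tag{7.4}
$$

**The remainders.** By (5.2) and (5.4),

$$
|\mathcal R_1|\lesssim\delta_1|\psi|+\tau\big(|a|+|\dot c|+|\psi|+|D\psi|\big),\qquad \Big|\int\omega\psi\,(G\mathcal R_1)'\Big|\le\int\omega\,(\widetilde G|\psi|)\,|\mathcal R_1| .
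$$

The term $\delta_1|\psi|$ contributes at most $C\delta_1\int\omega\mathfrak h$. For $\delta_1$ small, it and the similar term in (7.4) are absorbed by $\frac\kappa2\int\omega\mathfrak h$.

All the other errors contain the factor $\tau$. Put $\mathfrak a=|a|+|\dot c|+|\psi|+|\psi'|+\widetilde G|\psi|$. Apart from the integral over $v>v_*$ in (7.1), these errors are bounded by

$$
CM\int e^{-14\alpha|x|}\,\mathfrak a\,\big(\mathfrak a+|D\psi|+\sqrt{\mathfrak h}+\mathfrak h\big)\,dx .
$$

We have $\|\zeta\mathfrak a\|_{L^2}\lesssim\|\psi\|_{\widetilde\Sigma}+|\dot c|$. By Lemma 5.1,

$$
\|\mathfrak a\|_{L^\infty}\lesssim\delta_1,\qquad \big\|e^{-4\alpha|x|}\big(\mathfrak a+|D\psi|+\sqrt{\mathfrak h}\big)\big\|_{L^2}\lesssim\mathcal N_0 .
$$

Inserting these estimates and (7.4) in (7.3) proves (4.2). ∎

## 8. Kato smoothing for the linearized equation

In this section $c=c_0$. Let $\psi\in H^1_\alpha$, $\beta\in\mathbb C$ and $\operatorname{Re}\lambda\ge0$. The Laplace transform of (3.7) is

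$$
\lambda\ell-(s\ell)'+\psi'=Z, \tag{8.1}
$$

with $Z=aP'-\beta\,\partial_cP$. For each $w$, its unique solution in $L^2_\alpha$ is given by

$$
u(x):=s\ell(x)=\int_x^\infty\exp\Big(-\lambda\int_x^z\frac{dz_1}{s}\Big)(Z-\psi')(z)\,dz,\qquad \|u\|_\alpha\le\alpha^{-1}\|Z-\psi'\|_\alpha . \tag{8.2}
$$

Taking $a=-\int\psi\phi_c'\,dx$, we define $\mathcal M(\lambda):H^1_\alpha\times\mathbb C\to H^{-1}_\alpha\times\mathbb C$ by

$$
\mathcal M(\lambda)(\psi,\beta)=\big(-\psi''+e^{\phi_c}\psi-n[\ell],\ \beta-\Pi[\ell]\big).
$$

By (8.2), $\mathcal M$ is bounded on $\operatorname{Re}\lambda\ge0$ and analytic in a neighborhood of this half-plane. The following is proved in Section 10.

**Proposition 8.1.** *If $c_0-c_s$ is small, then $\mathcal M(\lambda)$ is invertible for $\operatorname{Re}\lambda\ge0$, and the inverses are uniformly bounded.*

**Proposition 8.2 (Kato smoothing).** *Let $I=[0,T]$, $\psi\in L^2(I,H^1_\alpha)$, $\beta\in L^2(I)$ and $a=-\int\psi\phi_c'\,dx$. Let $\ell$ solve (3.7) with $\ell(0)=0$. Then, uniformly in $T$,*

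$$
\|\psi\|_{L^2(I,H^1_\alpha)}+\|\beta\|_{L^2(I)}\lesssim\big\|-\psi''+e^{\phi_c}\psi-n[\ell]\big\|_{L^2(I,H^{-1}_\alpha)}+\|\beta-\Pi[\ell]\|_{L^2(I)} .
$$

*Proof.* Extend $(\psi,\beta)$ by zero for $t>T$. On $L^2(0,\infty)$, the map $\mathbf M$ from $(\psi,\beta)$ to the two expressions on the right is the Laplace multiplier with symbol $\mathcal M(\lambda)$. By Proposition 8.1, $\mathcal M(\lambda)^{-1}$ is bounded and analytic in $\operatorname{Re}\lambda>0$. By the Paley–Wiener theorem, $\mathbf M^{-1}$ is therefore bounded and causal, that is, $1_I\mathbf M^{-1}=1_I\mathbf M^{-1}1_I$. The estimate follows. ∎

## 9. Bounding $\|\psi\|_{\widetilde\Sigma}$ by Kato smoothing

We prove Lemma 4.4, assuming Proposition 8.1.

Let $\vartheta$ be the translate by $R$ of a fixed smooth cutoff with values in $[0,1]$, with $\vartheta=1$ for $x\le R$ and $\vartheta=0$ for $x\ge R+1$. Let $\eta_0$ be a smooth cutoff equal to $1$ on $|w|\le b+3r$ and to $0$ on $|w|\ge b+4r$. Set $\eta=\eta_0(W_{c_0})$, extended by zero to $v(p)\ge c_0$. Then $\mathcal T_{c_0}\eta=0$, and $\eta=1$ for $|p|\le b+2r$. The support of $\eta$ lies in

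$$
\Omega=\{v(p)<c_0,\ |W_{c_0}|\le b+4r\}\subset\{|p|\le b+5r\},
$$

which is invariant under the flow $\Phi_t$ of $\mathcal T_{c_0}$. We set

$$
k=\vartheta\eta,\qquad \tilde g=kg,\qquad \tilde\psi=\vartheta\psi,\qquad \tilde a=-\int\tilde\psi\phi_{c_0}',\qquad \Theta(t)=(e^{-\alpha R}+\delta_1)\,\mathcal N_R(t).
$$

**The localized equation.** By (3.9),

$$
(\partial_t+\mathcal T_{c_0})\tilde g=\Gamma_{c_0}(\tilde\psi,\tilde a,\dot c)+B_0+\partial_xB_1+\partial_pB_2, \tag{9.1}
$$

where $B_1=(\dot X-c_0)\tilde g$, $\ B_2=(\phi-\phi_{c_0})'\tilde g$ and

$$
\begin{aligned}
B_0={}&\vartheta\,\Gamma_c(\psi,a,\dot c)-\Gamma_{c_0}(\tilde\psi,\tilde a,\dot c)+(v-c_0)\vartheta'\eta g\\
&-(\dot X-c_0)\,g\,\partial_xk-(\phi-\phi_{c_0})'g\,\partial_pk .
\end{aligned}
$$

All the $B_j$ are supported in $\Omega$. We claim that

$$
\|e^{\alpha x}B_j\|_{L^2(\Omega)}\lesssim\Theta,\qquad j=0,1,2. \tag{9.2}
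$$

Indeed, by (3.5) and (5.3), the norms of $g$, $\psi$ and $\psi'$ in $L^2(\omega_R)$ are $O(\mathcal N_R)$. The coefficients $\dot X-c_0$, $(\phi-\phi_{c_0})'$ and $\partial_p(f_c-f_{c_0})$ are $O(\delta_1)$ in $L^\infty$. The terms that contain them are bounded by the first inequality in (2.2). The terms that contain $\vartheta'$ are bounded by the second. For the remaining terms we use

$$
|a|+|\dot c|\lesssim\mathcal N_R,\qquad |a-\tilde a|\lesssim e^{-\alpha R}\mathcal N_R,\qquad \big\|e^{\alpha x}\big(\vartheta\,\nabla_{x,c}f_c-\nabla_{x,c}f_c|_{c=c_0}\big)\big\|_{L^2}\lesssim e^{-\alpha R}+\delta_1 .
$$

These follow from Lemmas 3.1 and 5.1 and from $\mu\in C^2$. This proves (9.2).

Let $\ell$ solve (3.7) for the speed $c_0$ and the inputs $(\tilde\psi,\tilde a,\dot c)$, with $\ell(0)=0$. Write

$$
\tilde g=-\ell\,\partial_pf_{c_0}+g^\sharp .
$$

Then $g^\sharp$ solves (9.1) without the term $\Gamma_{c_0}$, and $g^\sharp(0)=\tilde g(0)$.

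**The transport estimate.** For a test function $z$, put $z_t=z\circ\Phi_t$. Since $\Phi_t$ preserves area,

$$
\iint g^\sharp(t)z=\iint\tilde g(0)z_t+\int_0^t\!\!\iint\big(B_0(t')z_{t-t'}-B_1(t')\partial_xz_{t-t'}-B_2(t')\partial_pz_{t-t'}\big)\,dt' .
$$

In $\Omega$ the flow moves to the left with speed at least $s_1=c_s-v(b+5r)$, which does not depend on $\varepsilon=\varepsilon(c_0)$. We have $0<v'\le1$ and $|\phi_{c_0}''|\le C_1\varepsilon^4$, with $C_1\geq 1$ independent of $\varepsilon$. Gronwall's inequality, applied to tangent vectors $(x_1,p_1)$ with the norm $\varepsilon^2|x_1|+|p_1|$, gives $|\nabla\Phi_t|\lesssim e^{C_1\varepsilon^2t}$.

For $\varepsilon$ small, $\kappa_1:=\varepsilon s_1/20-C_1\varepsilon^2$ is positive. Changing variables, we get

$$
\big\|e^{-\alpha x}(|z_t|+|\nabla z_t|)\big\|_{L^2(\Omega)}\lesssim e^{-\kappa_1t}\big\|e^{-\alpha x}(|z|+|\nabla z|)\big\|_{L^2(\Omega)} .
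$$

We apply this to functions $z=z(x)$ and to $z=q_{c_0}$. Using (9.2), $\|e^{\alpha x}\tilde g(0)\|_{L^2}\lesssim e^{\alpha R}\delta$ and Young's inequality in time, we obtain

$$
\Big\|\int g^\sharp dp\Big\|_{L^2(I,H^{-1}_\alpha)}+\Big\|\iint q_{c_0}g^\sharp\Big\|_{L^2(I)}\lesssim e^{\alpha R}\delta+\|\Theta\|_{L^2(I)} . \tag{9.3}
$$

**Conclusion.** By (3.8) and (3.9),

$$
\begin{aligned}
-\tilde\psi''+e^{\phi_{c_0}}\tilde\psi-n[\ell]={}&\int g^\sharp dp+\vartheta\int(1-\eta)g\,dp-2\vartheta'\psi'-\vartheta''\psi\\
&+\vartheta\big(e^{\phi_{c_0}}\psi-e^{\phi_c}(e^\psi-1)\big),\\
\dot c-\Pi[\ell]={}&\iint q_{c_0}g^\sharp+\iint(q_c-kq_{c_0})g .
\end{aligned}
$$

By (3.5), $\int(1-\eta)|g|\,dp\lesssim\mathfrak h$. Since $L^1\subset H^{-1}$,

$$
\Big\|\vartheta\int(1-\eta)g\,dp\Big\|_{H^{-1}_\alpha}\lesssim\int\vartheta e^{\alpha x}\mathfrak h\lesssim\mathcal H^{1/2}\mathcal N_R\le\Theta .
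$$

The terms containing $\psi$ are $O(\Theta)$ in $L^2_\alpha$, by (2.2) and Lemma 5.1. For the last integral, write

$$
q_c-kq_{c_0}=(q_c-q_{c_0})+(1-\vartheta)q_{c_0}+\vartheta(1-\eta)q_{c_0}.
$$

The three contributions are bounded by $C\delta_1\int\tau\mathfrak m$, $\ C\int_{x>R}\tau\mathfrak m$ and $C\int\tau\mathfrak h$. Each of these is $O(\Theta)$.

Proposition 8.2 and (9.3) now give

$$
\|\tilde\psi\|_{L^2(I,H^1_\alpha)}+\|\dot c\|_{L^2(I)}\lesssim e^{\alpha R}\delta+\|\Theta\|_{L^2(I)} .
$$

Finally, $\psi=\tilde\psi$ for $x\le R$, and $\zeta^2\le e^{-2\alpha R}\omega_R$ for $x\ge R$. So $\|\psi\|_{\widetilde\Sigma}\lesssim\|\tilde\psi\|_{H^1_\alpha}+\Theta$. This proves Lemma 4.4. ∎

## 10. Proof of Proposition 8.1

Here $c=c_0$ and $\varepsilon=\varepsilon(c_0)=20\alpha$. In Lemmas 10.1 and 10.2 the implicit constants are *independent of $\varepsilon$ and $\lambda$*.

We introduce the positive measure

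$$
d\pi=\frac{-\mu'(w)v(w)}{c-v(w)}\,dw,\qquad \int d\pi=c\,(1-\varepsilon^2),
$$

and the norm $\|u\|_\pi^2=\int\|u(\cdot,w)\|_\alpha^2\,d\pi$. Since $|\mu'|\lesssim|v|$, the Cauchy–Schwarz inequality gives

$$
\int|\mu'||u|\,dw\lesssim\Big(\int|u|^2d\pi\Big)^{1/2}. \tag{10.1}
$$

We first prove a linear virial inequality.

**Lemma 10.1.** *Let $\varepsilon$ be small, $\operatorname{Re}\lambda\ge0$, $\psi\in H^1_\alpha$ and $\|Z\|_\pi<\infty$. Let $u=s\ell$ be given by (8.2), and put $S=-\psi''+e^{\phi_c}\psi-n[\ell]$. Then*

$$
\|u-\psi\|_\pi+\|\psi'\|_\alpha+\varepsilon\|\psi\|_\alpha\lesssim\varepsilon\|\zeta\psi\|_\alpha+\varepsilon^{-2}\big(\|Z\|_\pi+\|S\|_{H^{-1}_\alpha}\big).
$$

*Proof.* Let $\langle\cdot,\cdot\rangle$ be the inner product of $L^2_\alpha$, and let $\langle u_1,u_2\rangle_1=\langle u_1,u_2\rangle+\langle u_1',u_2'\rangle$. Set

$$
\xi=Gn[\ell],\qquad j=\int u\,d\pi,\qquad J=-\int\mu'v(P)\ell\,dw,\qquad z=-\int\mu'Z\,dw .
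$$

Pairing (8.1) with $u$ and integrating against $\pi$, we get

$$
\alpha\|u\|_\pi^2+\operatorname{Re}\langle\psi',j\rangle\le\|Z\|_\pi\|u\|_\pi .
$$

Integrating (8.1) against $-\mu'dw$ and applying $G$, we get $\lambda\xi-c\xi'+GJ'=Gz$. We pair this with $\xi$ in $\langle\cdot,\cdot\rangle_1$. Since $GJ''=GJ-J$, the result is

$$
c\alpha\langle\xi,\xi\rangle_1-\operatorname{Re}\langle J,\xi'\rangle-2\alpha\operatorname{Re}\langle GJ,\xi\rangle\le|\langle Gz,\xi\rangle_1| .
$$

Adding the two inequalities gives

$$
\begin{aligned}
\alpha\big(\|u\|_\pi^2+c\langle\xi,\xi\rangle_1-2\operatorname{Re}\langle Gj,\xi\rangle\big)\le{}&\|Z\|_\pi\|u\|_\pi+|\langle Gz,\xi\rangle_1|+|\langle(\psi-\xi)',j\rangle|\\
&+|\langle J-j,\xi'\rangle|+2\alpha|\langle G(J-j),\xi\rangle| .
\end{aligned} \tag{10.2}
$$

The adjoint $G^*=e^{-2\alpha x}Ge^{2\alpha x}$ has norm at most $(1-\alpha^2)^{-1}$ on $L^2_\alpha$. It also satisfies $\|G^*\xi-\xi\|_\alpha\lesssim\|\xi'\|_\alpha+\varepsilon\|\xi\|_\alpha$. The bracket on the left of (10.2) equals

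$$
\|u-G^*\xi\|_\pi^2+c\|\xi'\|_\alpha^2+c\big(\|\xi\|_\alpha^2-(1-\varepsilon^2)\|G^*\xi\|_\alpha^2\big).
$$

As $\alpha=\varepsilon/20$, the last term is at least $\frac12c\,\varepsilon^2\|\xi\|_\alpha^2$. So the left side of (10.2) is $\gtrsim\varepsilon Y^2$, where

$$
Y=\|u-\xi\|_\pi+\|\xi'\|_\alpha+\varepsilon\|\xi\|_\alpha .
$$

We turn to the right side. Put $V=e^{\phi_c}-1$ and $Y_1=Y+\|S\|_{H^{-1}_\alpha}$. By Lemma 3.1,

$$
|V|+|P-w|\lesssim\varepsilon^2\zeta,\qquad |V'|\lesssim\varepsilon^3\zeta .
$$

From $\psi-\xi=GS-G(V\psi)$ we get $\|\psi-\xi\|_{H^1_\alpha}\lesssim\|S\|_{H^{-1}_\alpha}+\varepsilon Y$. Hence

$$
\|u-\psi\|_\pi+\|\psi'\|_\alpha+\varepsilon\|\psi\|_\alpha\lesssim Y_1,\qquad \|\zeta u\|_\pi\lesssim\|\zeta\psi\|_\alpha+Y_1 . \tag{10.3}
$$

By (10.1), $\|J-j\|_\alpha\lesssim\varepsilon^2\|\zeta u\|_\pi$. Also,

$$
|\langle G(V\psi)',j\rangle|=|\langle(V\psi)',G^*j\rangle|\lesssim\varepsilon^2Y_1\|\zeta G^*j\|_\alpha\lesssim\varepsilon^2Y_1\|\zeta u\|_\pi .
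$$

For the terms containing $Z$, $z$ and $S$ we use $\|u\|_\pi+\|\xi\|_{H^1_\alpha}\lesssim\varepsilon^{-1}Y$. Altogether,

$$
\varepsilon Y^2\lesssim\varepsilon^{-1}\big(\|Z\|_\pi+\|S\|_{H^{-1}_\alpha}\big)Y+\varepsilon^2\big(\|\zeta\psi\|_\alpha+Y_1\big)Y_1 .
$$

For $\varepsilon$ small this yields $Y_1\lesssim\varepsilon\|\zeta\psi\|_\alpha+\varepsilon^{-2}(\|Z\|_\pi+\|S\|_{H^{-1}_\alpha})$. We conclude by (10.3). ∎

Let $L=-\partial_y^2+1-2Q$. We use the following result of Pego and Weinstein [19] on the KdV soliton:

*If $0<\theta_0<1/\sqrt3$, then $\partial_yL$ has no eigenvalue $\Lambda\neq0$ with $\operatorname{Re}\Lambda\ge0$ in $L^2_{\theta_0}$.*

We take $\theta_0=1/20$.

**Lemma 10.2.** *Let $\varepsilon$ be small, $\operatorname{Re}\lambda\ge0$ and $a\in\mathbb C$. Suppose that $\psi\in H^1_\alpha$, that $\ell$ solves (8.1) with $Z=aP'$, and that*

$$
-\psi''+e^{\phi_c}\psi=n[\ell],\qquad \Pi[\ell]=0 .
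$$

*Then $(\ell,\psi,a)$ is a multiple of $(P',\phi_c',\lambda)$.*

*Proof.* The triple $(P',\phi_c',\lambda)$ satisfies all the hypotheses. Define

$$
\Xi=-\int\frac{\mu'}s\,\partial_x^{-1}\ell\,dw,\qquad \Xi_0=-\int\frac{\mu'}s\,(P-w)\,dw .
$$

Applying $\partial_x^{-1}$ to (8.1) gives $u=\psi+\lambda\partial_x^{-1}\ell-a(P-w)$. We insert this in the Poisson equation and find

$$
\mathcal A\psi=\lambda\Xi-a\Xi_0 . \tag{10.4}
$$

From now on we use the variable $y=\varepsilon x$. By Lemma 3.1,

$$
\varepsilon^{-2}\mathcal A=L+O(\varepsilon^2),\qquad \varepsilon^{-2}\Xi_0=\sigma_1\nu^{-1}Q+O(\varepsilon^2e^{-9|y|/10}),
$$

where the first error is a multiplication operator. In particular $\int\Xi_0Q_\varepsilon\,dy>0$. For $\ell=P'$ we have $\Xi=\Xi_0$. So, after subtracting a multiple of $(P',\phi_c',\lambda)$, we may assume

$$
\int\Xi\,Q_\varepsilon\,dy=0 . \tag{10.5}
$$

We must show that the triple then vanishes.

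Testing (10.4) against $Q_\varepsilon$ gives $|a|\lesssim\|\zeta\psi\|_{L^2_{\theta_0}}$, where now $\zeta=e^{-|y|/2}$. If $\psi=0$, then $a=0$, and $\ell=0$ by (8.2). So if the lemma fails, there is a sequence $\varepsilon\to0$ of solutions satisfying (10.5) and $\|\zeta\psi\|_{L^2_{\theta_0}}=1$.

Along this sequence $a$ is bounded, and $|Z|\lesssim\varepsilon^3e^{-9|y|/10}$. Lemma 10.1, with its norms written in the variable $y$, gives

$$
\|\psi\|_{H^1_{\theta_0}}\lesssim1,\qquad \|u-\psi\|_\pi\lesssim\varepsilon .
$$

Passing to a subsequence, $a$ converges and $\psi\rightharpoonup\psi_\infty$ in $H^1_{\theta_0}$. Multiplication by $\zeta$ is compact from $H^1_{\theta_0}$ to $L^2_{\theta_0}$, so $\psi_\infty\ne0$. Since $s=c_s-v(w)+O(\varepsilon^2)$, estimate (10.1) gives

$$
\varepsilon\Xi=-\int\frac{\mu'}s\,\partial_y^{-1}\Big(\frac us\Big)dw\ \rightharpoonup\ \sigma_1\partial_y^{-1}\psi_\infty\neq0\qquad\text{in }L^2_{\theta_0}.
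$$

Divide (10.4) by $\varepsilon^2$, and test it against a function in $C_c^\infty$ that does not annihilate this limit. This shows that $\lambda/\varepsilon^3$ is bounded. Along a further subsequence, (10.4), (10.5) and $\varepsilon^{-1}\Pi[\ell]=0$ give in the limit

$$
L\psi_\infty=\Lambda\,\partial_y^{-1}\psi_\infty-a_\infty Q,\qquad \int Q\,\partial_y^{-1}\psi_\infty=0,\qquad \int Q\,\psi_\infty=0, \tag{10.6}
$$

for some $a_\infty\in\mathbb C$ and some $\Lambda$ with $\operatorname{Re}\Lambda\ge0$.

If $\Lambda\ne0$, then $z=\psi_\infty-a_\infty\Lambda^{-1}\partial_yQ$ solves $\partial_yLz=\Lambda z$. So $z=0$ by the result of [19].

If $\Lambda=0$, we use $L(Q+\frac12y\partial_yQ)=-Q$ and the fact that $\partial_yQ$ spans the kernel of $L$ in $L^2_{\theta_0}$. They give $\psi_\infty=a_\infty(Q+\frac12y\partial_yQ)+k\,\partial_yQ$ for some $k\in\mathbb C$. The last condition in (10.6) forces $a_\infty=0$.

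In both cases $\psi_\infty$ is a multiple of $\partial_yQ$. The second condition in (10.6) then gives $\psi_\infty=0$, a contradiction. ∎

*Proof of Proposition 8.1.* Fix $\varepsilon$ small. Constants may again depend on it.

*Injectivity.* Let $\mathcal M(\lambda)(\psi,\beta)=0$. By (8.1), $P'=\phi_c'/s$ and $\mathcal A\phi_c'=0$,

$$
\lambda\Pi[\ell]=\iint\mu'P'(u-\psi)\,dw\,dx-d_c\beta=-\int\phi_c'\,\mathcal A\psi\,dx-d_c\beta=-d_c\beta .
$$

Since $\beta=\Pi[\ell]$ and $d_c>0$, we get $\beta=\Pi[\ell]=0$. By Lemma 10.2, $\psi=k\phi_c'$ and $a=k\lambda$ for some $k\in\mathbb C$. By the definition of $\mathcal M$, also $a=-k\|\phi_c'\|_{L^2}^2$. Hence $k=0$.

*Large $\lambda$.* From $\lambda\ell=(u-\psi)'+Z$ and (8.2),

$$
\|n[\ell]\|_{H^{-1}_\alpha}+|\Pi[\ell]|\lesssim|\lambda|^{-1}\big(\|\psi\|_{H^1_\alpha}+|\beta|\big).
$$

So as $|\lambda|\to\infty$ in the half-plane, $\mathcal M(\lambda)$ converges in norm to $\operatorname{diag}(-\partial_x^2+e^{\phi_c},1)$. This operator is invertible, because $e^{\phi_c}-1$ is small.

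*Surjectivity.* By Lemma 10.1,

$$
\|\psi\|_{H^1_\alpha}+|\beta|\lesssim\|\mathcal M(\lambda)(\psi,\beta)\|+\|\zeta\psi\|_\alpha+|\beta| .
$$

The last two terms are compact seminorms, so $\mathcal M(\lambda)$ is semi-Fredholm. Its index is constant on the connected set $\operatorname{Re}\lambda\ge0$, and it is zero for large $\lambda$. Being injective, $\mathcal M(\lambda)$ is therefore invertible. The inverse is continuous in $\lambda$ and has a limit at infinity, so it is uniformly bounded. ∎

## Appendix A. Proof of Lemma 3.1

Let $d\varpi=-2w\mu'(w)\,dw$, which is a probability measure on $(0,b)$. Put $Z_c=v/\big(w(c^2-v^2)\big)$, where $v=v(w)$. By parity, $\sigma(c)=\int Z_c\,d\varpi$.

If $\gamma\ge1$ and $c=\gamma^{-1/2}=\sup v$, then $Z_c=\gamma\sqrt{1+\gamma w^2}>1$. Hence $c_s$ exists and exceeds $\sup v$. If $\gamma=0$ and $b\le1$, Jensen's inequality gives $\int\mu(p)(b-p)^{-2}dp>1$, so $c_s$ exists.

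We have $N(0,c)=1$ and $\partial_\phi N(0,c)=\sigma(c)$. Using $v'=v/\big(w(1+\gamma w^2)\big)$ and then Cauchy–Schwarz,

$$
\partial_\phi^2N(0,c_s)=\int\frac{vv'(3c_s^2+v^2)}{w(c_s^2-v^2)^3}\,d\varpi\ \ge\ 3\int\frac{Z_{c_s}^2}{1+\gamma w^2}\,d\varpi\ \ge\ \frac3{1+3\gamma\int p^2\mu\,dp}>1 .
$$

Set $\nu=\frac12\big(\partial_\phi^2N(0,c_s)-1\big)>0$. Since $\sigma'(c_s)\neq0$, the speed $c$ is a smooth function of $\varepsilon^2$. The substitution $\phi_c=\nu^{-1}\varepsilon^2Q_\varepsilon(\varepsilon x)$ turns (3.1) into

$$
\partial_y^2Q_\varepsilon=Q_\varepsilon-Q_\varepsilon^2+\varepsilon^2Q_\varepsilon^2\,\mathsf r(Q_\varepsilon,\varepsilon^2),
$$

with $\mathsf r$ smooth. At $\varepsilon=0$ this conservative equation has the homoclinic solution $Q$, whose turning point $3/2$ is a simple zero of the potential. So an even homoclinic solution persists and depends smoothly on $\varepsilon^2$. The origin is a saddle with exponents $\pm1$, and the stable manifold theorem with parameters gives the stated decay. The first formula in (3.2) follows by Taylor expansion.

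Finally, with $y=\varepsilon x$,

$$
P-w=\frac{\phi_c}{c-v(w)}\big(1+O(\varepsilon^2)\big),\qquad \partial_cP=\frac{\partial_c\phi_c-(P-w)}s,\qquad \partial_c\phi_c=\frac{\sigma_1}\nu\big(Q+\tfrac12y\partial_yQ\big)+O(\varepsilon^2).
$$

Since $-\int\mu'(c_s-v)^{-2}dw=\sigma_1$, we obtain $d_c=\frac34\varepsilon\,\sigma_1^2\nu^{-2}\|Q\|_{L^2}^2+O(\varepsilon^3)>0$. ∎

## Appendix B. The Cauchy problem

**Lemma B.1.** *For admissible $f_0$, system (1.1) has a unique global $C^1$ solution with $\phi(t)\in H^1$ and with $f(t)$ admissible, locally uniformly in $t$. Moreover $\phi\in C^1([0,\infty),H^1)$.*

*Proof.* Let $\mathcal Y$ be the space of continuous functions with finite norm $\|(1+x^2)\,\cdot\,\|_\infty$. For $\rho\in1+\mathcal Y$, the equation $-\phi''+e^\phi=\rho$ has a unique solution in $H^1$, obtained by convex minimization [1, Remark 1.2]. The coercivity estimate there bounds its norm in terms of $\|\rho-1\|_{L^2}$.

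The difference of two solutions satisfies $(-\partial_x^2+V)(\phi_1-\phi_2)=\rho_1-\rho_2$, with $V$ bounded above and below by positive constants. By the maximum principle, $\rho\mapsto(\phi,\phi',\phi'')\in\mathcal Y^3$ is Lipschitz on bounded sets.

Given $\rho$ on $[0,t_0]$, transport $f_0$ along the characteristics of $\phi$ and integrate in $p$. The characteristics of two densities differ by $O\big(t_0(1+x^2)^{-1}\sup_t\|\rho_1-\rho_2\|_{\mathcal Y}\big)$. Since $f_0$ is Lipschitz with bounded support in $p$, this map is a contraction on a ball for small $t_0$. This gives local existence and uniqueness. Also $\dot\rho=-\partial_x\int v(f-\mu)dp$ is continuous in $H^{-1}$, so the implicit function theorem gives $\phi\in C^1_tH^1$.

Identities (7.1) and (7.2) also hold relative to the background, that is, with $(f_c,\phi_c,E_c,X)$ replaced by $(\mu,0,K,0)$. They then have no remainders and need no smallness. So

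$$
\iint H(f,K)\,dp\,dx+\int\big(\tfrac12\phi'^2+U(\phi)\big)dx
$$

is conserved. Since $U(\phi)\gtrsim\min(\phi^2,1)$, this bounds $\|\phi\|_\infty$. By (3.5) and $\phi=G(\rho-e^\phi+\phi)$, it also bounds $\|\phi'\|_\infty$.

Hence the support in $p$ grows at most linearly, and $\rho$ and $\phi''$ stay bounded on bounded time intervals. Gronwall's inequality along characteristics then bounds $\nabla f$ and $(1+x^2)(f-\mu)$ on such intervals. So the solution is global. ∎
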